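\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[subsection]{Notations}
\def\F{{\mathbb F}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\K{{\mathbb K}}\def\U{{\mathbb U}}\def\D{{\mathbb D}}\def\E{{\mathbb E}}
\def\C{{\mathcal C}}\def\G{{\mathcal G}}\def\M{{\mathcal M}}\def\N{{\mathcal N}}
\def\mo{{\mathfrak o}}\def\mm{{\mathfrak m}}
\def\La{\Lambda}\def\Ga{\Gamma}\def\Om{\Omega}
\def\td{{\rm td}}\def\rk{{\rm rk}}\def\pf{{\rm perf}}
\def\Hom{{\rm Hom}}\def\End{{\rm End}}\def\Gal{{\rm Gal}}\def\Spec{{\rm Spec}\,}
\def\st#1{{}^*\hspace{-1pt}#1}
\def\step#1{\medskip\noindent{\em Step #1.}}

\title[Sections with few zeros]{Sections with few zeros in positive characteristic}
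\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, in positive characteristic, Koll\'ar's conjectures on the zeros of sections of line bundles on curves and on linear combinations of points of abelian varieties.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\K\ne\overline\F_p$ be an algebraically closed field of characteristic $p>0$. Let $A$ be an abelian variety of dimension $g$ over $\K$ and $X\subset A^r$ a closed subvariety. A point $a\in A(\K)$ is called {\em $X$-dependent} if
$$
na=\varphi_1(x_1)+\cdots+\varphi_r(x_r)
$$
for some integer $n\neq0$, some $\varphi_i\in\End(A)$ and some $(x_1,\dots,x_r)\in X(\K)$. A tuple $e\in A(\K)^N$ is {\em independent} if no proper algebraic subgroup of $A^N$ contains it. Densities in $\Z^N$ are computed with the boxes $[-T,T]^N$. We prove:

\begin{Theo}\label{thm:main}
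Suppose that $\dim X<g$ and $N>4rg^2$. There is an independent tuple $e\in A(\K)^N$ such that
$$
\{b\in\Z^N\mid b_1e_1+\cdots+b_Ne_N\ \text{is $X$-dependent}\}
$$
has density zero. If $\K=\overline{\F_p(t)}$, this holds for every independent tuple. In particular, the points which are not $X$-dependent are Zariski dense in $A$.
\end{Theo}

\begin{Theo}\label{thm:curves}
Let $C$ be a smooth projective curve of genus $g$ over $\K$ and $d\ge1$. For a Zariski dense set of line bundles $\mathcal L\in{\rm Pic}^d(C)$, every nonzero section of every power $\mathcal L^m$, $m\ge1$, has at least $g$ distinct zeros.
\end{Theo}

These theorems establish Conjectures 17 and 16 of Koll\'ar \cite{Ko} in positive characteristic. The conjectures concern ``most'' points and line bundles, and Theorem~\ref{thm:main} gives a precise sense to this word. Over uncountable fields they follow from a dimension count, so the issue is with countable fields. An analogue for nodal rational curves is proved in \cite{Ko}.

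In characteristic zero the argument of Section~\ref{sect:proof} reduces the conjectures to the Zilber--Pink conjecture for abelian varieties over $\overline\Q$, a proof of which is announced in \cite{OA}. In characteristic $p$ the Zilber--Pink statement is false. If a curve $C\subset A$ is defined over $\F_q$ and $\pi$ is the Frobenius endomorphism, then the points $(z,\pi^az)$ are dense in $C\times C$ and lie in subgroups of codimension $g$. We bound the number of linear relations on a point which are {\em not} accounted for by Frobenius (Corollary~\ref{coro:rank}).

We work in a saturated separably closed field, as Hrushovski does in \cite{Hr}. For the role of Frobenius orbits see Moosa and Scanlon \cite{MS}. For versions of Ax's theorem \cite{Ax} for constant groups in characteristic $p$ see Kowalski \cite{Kow} and \cite{Gr}; we need one for nonconstant $p$-divisible groups. Our use of overconvergent isocrystals follows Ambrosi \cite{Am}.

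\section{Basic facts on $p$-divisible groups}
\label{sect:basic}

\begin{nota}
We write $\td$ for the transcendence degree. The {\em locus} of a point over a field is its Zariski closure over the algebraic closure of that field. For a field $F$ put
$$
R_F:=F^\pf\otimes_FF^\pf,
$$
an $F^\pf$-algebra via the first factor. If $t$ is a $p$-basis of $F$, then $R_F=F^\pf[\epsilon^{1/p^\infty}]/(\epsilon)$, with $\epsilon=1\otimes t-t\otimes1$.

For a $p$-divisible group $\G$, let $T\G=\varprojlim\G[p^n]$, an affine group scheme. Its groups of points are torsion free and $p$-adically separated. Put $V\G(R)=T\G(R)\otimes\Q$. Kernels and quotients of $p$-divisible groups are taken up to isogeny. A {\em standard} group is one of the connected simple groups of the Dieudonn\'e--Manin classification, defined over $\F_p$. For an abelian variety $B$, we denote by $B^\circ$ the connected part of $B[p^\infty]$.
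\end{nota}

\begin{lemm}\label{lemm:pdiv}
{\rm(1)} Let $L$ be separably closed and $\Om/L$ separable. Homomorphisms and $p$-divisible subgroups of $p$-divisible groups over $L$ are the same over $L$ and over $\Om$.

{\rm(2)} Let $\G\ne0$ be a connected $p$-divisible group with constant Newton polygon over a strictly henselian regular local $\F_p$-algebra $O$. Then $\G$ has a standard quotient. Over $O^\pf$ it has an isogeny onto a product of standard groups, of degree bounded in terms of its height.
\end{lemm}

\begin{proof}
For algebraically closed $L$, (1) follows from the Dieudonn\'e--Manin classification. In general, use that $\overline L$ and $\Om$ are linearly disjoint over $L$. Part (2) is \cite[2.1, 3.1, 3.2]{OZ}, combined with the bound of \cite{Ma} over $\overline\F_p$.
\end{proof}

Let $\G$ be connected. A $T\G$-torsor over $F$ has a single point, with purely inseparable residue field, and hence a unique $F^\pf$-point. By flat descent, $H^1(F,T\G)$ is the group of cocycles in $T\G(R_F)$. Put
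$$
H(F,\G):=H^1(F,T\G)\otimes\Q\subset V\G(R_F).
$$
This is left exact in $\G$.

\begin{lemm}\label{lemm:inj}
If $F'/F$ is separable or finitely generated, then $H(F,\G)$ injects into $H(F',\G)$.
\end{lemm}

\begin{proof}
The separable case is clear. It remains to treat a finite purely inseparable extension. A torsor with an $F'$-point has its cocycle in $T\G(F'\otimes_FF')$. This group vanishes, since the points of $\G$ in an Artinian ring have bounded order.
\end{proof}

\section{An inequality of Ax type}
\label{sect:ax}

\begin{nota}\label{nota:L}
In Sections~\ref{sect:ax}--\ref{sect:curves}, $\Om$ is a separably closed field with $p$-basis $t$. The field $\C:=\bigcap_n\Om^{p^n}$ is algebraically closed. Let $L$ be the separable closure of $\C(t)$ in $\Om$. The extension $\Om/L$ is separable.
\end{nota}

The use of constants in the next proof is modeled on Picard--Vessiot theory (see \cite{Ta}).

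\begin{prop}\label{prop:ax}
Let $L\subset F\subset\Om$ with $[F:F^p]=p^{d+1}$, and let $\G$ be a connected $p$-divisible group over $L$. Suppose that $\xi\in H(F,\G)$ vanishes over $\Om$, and that $f\xi\neq0$ for every nonzero homomorphism $f$ over $L$ from $\G$ to a standard group. Then $\dim\G\le d$.
\end{prop}

\begin{proof}
We use induction on $\dim\G$. Choose a standard quotient $f:\G\to G$. We may assume that $f\xi$ is the class of a torsor $P$. Let $\phi$ be the Frobenius endomorphism of $G$. Then $P=\varprojlim P_n$, where $P_n$ is a torsor under $TG/\phi^nTG=G[\phi^n]$. The residue field $F_n$ of $P_n$ lies in $\Om$, since $P(\Om)\ne\emptyset$. Put $E=\bigcup F_n$.

\step{1} The map $P_{n+1}\to P_n$ is the relative Frobenius onto its image, so $F_n=F\cdot F_{n+1}^p$. Thus $\rho_n:=\log_p[F_{n+1}:F_n]$ is the least number of generators of $F_{n+1}$ over $F$, and
$$
\rho_n\le\rho_{n+1}\le\dim G.
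$$
For large $m$, replace $F$ by $F_m$ and $f$ by $\phi^{-m}f$. The hypotheses persist, by Lemma~\ref{lemm:inj}, and now $\rho_n=\rho$ for all $n$. We have $\rho>0$, since $f\xi\ne0$. The extension $F_n/F$ has $\rho$ generators, exponent at most $n$ and degree $p^{n\rho}$. Hence
$$
E\otimes_FF_n\simeq E[z_1,\dots,z_\rho]/(z_1^{p^n},\dots,z_\rho^{p^n}).
$$

\step{2} We show that $\rho=\dim G$. The cocycle of $P_n$ defines a surjection
$$
E\otimes_{\F_p}\mathcal O(G[\phi^n])\longrightarrow E\otimes_FF_n\subset E\otimes_FF_{n+m}.
$$
Each element of $\mathcal O(G[\phi^n])$ is a $p^m$-th power in $\mathcal O(G[\phi^{n+m}])$. In the monomial basis of $E\otimes_FF_{n+m}$, the matrix of this linear map therefore has entries in $E^{p^m}$. Its kernel is defined over $E^{p^m}$ for every $m$, and so over $\C$.

Let $Z_n\subset G[\phi^n]_\C$ be the corresponding subscheme and $Y_n=\Spec F_n\subset P_n$. The map $(a,a')\mapsto(a,a'-a)$ is an isomorphism $Y_n\times_FY_n\to Y_n\times_\C Z_n$. It follows that $Z_n$ is closed under addition, so it is a subgroup of order $p^{n\rho}$. Moreover, $\phi(Z_{n+1})=Z_n$.

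Let $M$ be the contravariant Dieudonn\'e module of $G_\C$. The direct limit of the Dieudonn\'e modules of the $Z_n$ is $M[1/p]/M'$, for a Dieudonn\'e submodule $M'\supset M$. It is nonzero and $G$ is simple, so the subisocrystal $\bigcap p^nM'$ vanishes. Since $W(\C)$ is complete, $M'$ is finitely generated. Thus the index of $Z_n$ in $G[\phi^n]$ is bounded, and $\rho=\dim G$.

Consequently $P=\Spec E$ and $E\otimes_FE=\mathcal O(TG_E)$. The map on absolute differentials induced by $F_n\subset F_{n+1}$ has rank $d+1-\rho$. Hence
\begin{equation}\label{eqn:drop}
[E:E^p]=p^{d'+1},\qquad 0\le d'\le d-\dim G,
\end{equation}
the lower bound coming from $t\notin\Om^p$.

\step{3} Let $G'$ be standard and $R$ a $\C$-algebra. Frobenius is surjective on $\mathcal O(TG')$, and $\bigcap_m(E^{p^m}\otimes_\C R)=R$. Therefore
\begin{equation}\label{eqn:const}
TG'(E\otimes_\C R)=TG'(R).
\end{equation}

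\step{4} Over $E$, the class $\xi$ comes from $\G'=\ker f$. By \eqref{eqn:drop} and induction, it suffices to show that it survives in every standard quotient $G'$ of $\G'$. Suppose that it does not. Pushing out, we get an extension
$$
0\to G'\to\G_1\to G\to0
$$
over $L$ and a class $\xi_1\in H(F,\G_1)$ which lifts $P$ and vanishes over $E$. After a further pushout by a power of $p$, it is integral. Its cocycle lies in $T\G_1(E\otimes_FE)$, so it is a section $s$ of $T\G_1\to TG$ as $E$-schemes.

By \eqref{eqn:const}, the factor set $s(u+u')-s(u)-s(u')$ is defined over $\C$. Over $E$, the extension thus comes from $\C$, and it splits up to isogeny. By Lemma~\ref{lemm:pdiv}(1), it splits up to isogeny over $L$. Write $s(u)=(u,k(u))$ accordingly. By \eqref{eqn:const} again, $k$ is defined over $\C$, and the cocycle identity says that $k$ is additive. So $k$ comes from $\Hom(G,G')\otimes\Q$. The map $(u,u')\mapsto u'-k(u)$ kills $\xi_1$, contradicting the hypothesis.
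\end{proof}

\section{Kummer classes: generalities}
\label{sect:kummer}

Let $B$ be an abelian variety over a separably closed field $F$. The group
$$
\tilde B:=\big(\varprojlim\nolimits_{\,p}B(\overline F)\big)\otimes\Q
$$
is an extension of $B(\overline F)\otimes\Q$ by the \'etale Tate module $V_pB$. We write $\tilde y$ for a lift of $y$. For $\tilde y=(y_n)$ with $y_0\in B(F)$, put $\kappa(\tilde y)=(1\otimes y_n-y_n\otimes1)_n$. This extends to a homomorphism
$$
\kappa:\tilde B\to H(F,B^\circ),
$$
functorial in $B$ and $F$ and $\Q_p$-linear on $V_pB$. The torsor attached to $\tilde y$ is the limit of the connected components of $[p^n]^{-1}(y_0)$ through the $y_n$.

\begin{lemm}\label{lemm:fiber}
Let $B$ be defined over $L$. Let $y\in B(\Om)$ have locus $W$ over $L$, let $B_y$ be the abelian subvariety generated by $W-W$, and let $F$ be the separable closure of $L(y)$. If $f:B^\circ\to G$ is a homomorphism over $L$ such that $f\kappa(\tilde y)\in H(F,G)$ comes from $H(L,G)$, then $f$ vanishes on $B_y^\circ$.
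\end{lemm}

\begin{proof}
Extend scalars to $\overline L$. Then $f\kappa(\tilde y)=0$ for every lift $\tilde y$. A sufficiently long sum $\zeta$ of differences of independent generic points of $W$ is generic in $B_y$. By additivity and Lemma~\ref{lemm:inj}, $f\kappa(\tilde\zeta)=0$ over the separable closure of $\overline L(\zeta)$. The $TB_y^\circ$-torsor attached to $\tilde\zeta$ is reduced, because the generic fibers of $[p^n]$ on $B_y$ are reduced. Its quotient by $\ker f$ is thus a reduced trivial torsor under the image of $TB_y^\circ$, and this image is zero.
\end{proof}

\begin{defn}
For $A$ over $F$ and a product $G$ of standard groups, let $S(A,G)\subset VG(R_F)$ be the $\Q_p$-span of the elements
$$
\psi\kappa(u),\qquad \psi\in\Hom_{\overline F}(A^\circ,G),\quad u\in V_pA.
$$
\end{defn}

The space $S(A,G)$ is finite-dimensional.

\begin{defn}
Let $B$ be defined over $L$. A point $y\in B(\Om)$ is {\em free} if no nonzero endomorphism of $B$ sends it into the image of ${\rm Tr}_{\overline L/\C}(B)(\C)$.
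\end{defn}

The image of a free point in a quotient of $B$ is free.

\section{Kummer classes: curves}
\label{sect:curves}

Let $Y$ be a smooth curve over a finite field, $L_0$ its function field, $B/Y$ an abelian scheme with constant Newton polygon and $y$ a section. The $p$-divisible group $\M$ of the 1-motive defined by $y$ is an extension of $\Q_p/\Z_p$ by $B[p^\infty]$. Contravariant Dieudonn\'e theory, which is fully faithful, gives an exact sequence of $F$-isocrystals
$$
0\to\mathbf 1\to\mathbf D(\M)\to\mathbf D(B)\to0.
$$
We rely on three results.
\begin{itemize}
\item[(a)] After shrinking $Y$, this is a sequence of overconvergent $F$-isocrystals, and $\mathbf D(B)$ is semisimple as such (\cite{Am}, \cite{Pa}).
\item[(b)] A sub-$F$-isocrystal of an overconvergent $F$-isocrystal with constant slopes has the same minimal slope part as the smallest overconvergent subobject containing it (\cite[Theorem 1.2.2]{DA}).
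\item[(c)] Restriction of $F$-isocrystals to the generic point is fully faithful, and $\End(B)\otimes\Z_p=\End(B[p^\infty])$ over $L_0$ (\cite[Theorems 1.1, 2.6]{dJ}).
\end{itemize}

\begin{prop}\label{prop:indep}
Let $A,B$ be abelian varieties over $L$, let $y\in B(L)$ be free, and let $f:B^\circ\to G$ be a nonzero homomorphism over $L$ to a standard group. Then $f\kappa(\tilde y)\notin S(A,G)$.
\end{prop}

\begin{proof}
Suppose otherwise. Replace $A$ by $A\times B$, so that the choice of the lift $\tilde y$ is irrelevant.

\step{1} We reduce to $\C=\overline\F_p$. By Lemma~\ref{lemm:pdiv}(1), we may assume that $\C$ is the algebraic closure of the function field of a smooth variety $\mathcal S/\overline\F_p$. After changing $\mathcal S$, the data $A,B,y$ extend, with constant Newton polygons, to a scheme $\mathcal Y$ which is \'etale over $\mathcal S\times\mathbb A^1_t$ and has geometrically connected fibers over $\mathcal S$.

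Fix a prime $\ell\neq p$. Let $\Delta$ be the algebraic monodromy group of the $\ell$-adic Tate module of the 1-motive of $y$ on $\mathcal Y_\C$. Let $U\subset V_\ell B$ be the subgroup of $\Delta$ acting trivially on $V_\ell B$. It is stable under the Galois group of a finitely generated field of definition. The semisimplicity and isogeny theorems of Zarhin and Mori (see \cite[XII]{MB}) show that $\Delta/U$ is reductive and that $U=\ker\alpha$ for some $\alpha\in\End(B)\otimes\Q_\ell$. The $\ell$-adic Kummer class of $\alpha y$ on $\mathcal Y_\C$ then vanishes. By the Lang--N\'eron theorem and freeness, $\alpha=0$. So $U=V_\ell B$.

The geometric monodromy group is the same on $\mathcal Y_s$ for all $s$ in a dense open subset of $\mathcal S$ \cite[8.18.2]{Ka}. Fix such a closed point $s$. Then no nonzero endomorphism of $B_s$ kills $y_s$. As points over $\overline\F_p$ are torsion, $y_s$ is free.

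Let $O\subset L$ be the strict henselization of $\mathcal Y$ at the generic point of $\mathcal Y_s$, with residue field $L_s$, and put $O'=O\otimes_{\mathcal O_{\mathcal S}}\mathcal O_{\mathcal S}^\pf$. By Lemma~\ref{lemm:pdiv}(2), up to powers of $p$, all homomorphisms from $A^\circ$ and $B^\circ$ to $G$ are defined over $O^\pf$, and $f_s\ne0$. The points $\tilde y$ and $u\in V_pA$ are also defined over $O^\pf$. The ring
$$
O^\pf\otimes_{O'}O^\pf=O^\pf[\epsilon^{1/p^\infty}]/(\epsilon)
$$
injects into $R_L$ and maps onto $R_{L_s}$. Hence the linear relation expressing $f\kappa(\tilde y)\in S(A,G)$ specializes. So does the equality of the two pullbacks of $f$ to $R_L$, and thus $f_s$ is defined over $L_s$.

\step{2} Now $A,B,y$ are defined over a curve $Y$ as above. Let
$$
\mathcal F=\{f'\in\Hom_L(B^\circ,G)\otimes\Q\mid f'\kappa(\tilde y)\in S(A,G)\}.
$$
This space is nonzero and stable under $\Gal(L/L_0)$. Let $\tau$ be a Frobenius element at a closed point of $Y$ with residue field $\F_q$, and let $\lambda$ be the slope of $G$. On $V_pA$, the eigenvalues of $\tau$ have complex absolute value $q^{1/2}$. By Lemma~\ref{lemm:pdiv}(2), the space $\Hom_{\overline L}(A^\circ,G)\otimes\Q$ is unramified on $Y$ and can be computed on the fiber. There $\tau$ acts by $\psi\mapsto\pi_G\psi\pi_A^{-1}$, where $\pi_G,\pi_A$ are the $q$-Frobenius endomorphisms. So the eigenvalues have absolute value $q^{\lambda-1/2}$ on $\mathcal F$, and $q^\lambda$ on $S(A,G)$.

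Since $\tau-1$ is invertible on $V_pB$, we can choose $\tilde y$ fixed by $\tau$. The map $f'\mapsto f'\kappa(\tilde y)$ on $\mathcal F$ is then $\tau$-equivariant, hence zero. By Galois stability, $\mathcal F$ kills $\kappa$ of every conjugate of $\tilde y$.

\step{3} We have $\M^\circ=B^\circ$ and $V_p\M=V_pB\oplus\Q_p\tilde y$. Over $L$, the connected-\'etale sequence of $\M$ is classified by $\kappa:V_p\M\to H(L,B^\circ)$. Let $\mathcal H\subsetneq B^\circ$ be the common kernel of $\mathcal F$. Let $\mathcal E$ be the \'etale $p$-divisible group whose rational Tate module is spanned by the conjugates of $\tilde y$. By Step 2, $\mathcal E$ lifts to $\M/\mathcal H$. The lift is unique, hence defined over $L_0$. Its cokernel $\mathcal Q$ is nonzero, and $B[p^\infty]\to\mathcal Q$ is surjective.

Both $\mathcal F$ and $\mathcal E$ are unramified on $Y$. By (c), the maps defining $\mathcal H$ and $\mathcal Q$ extend to maps of $F$-isocrystals on $Y$. We obtain
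$$
0\ne\mathbf D(\mathcal Q)\subset\mathbf D(\M),\qquad\mathbf D(\mathcal Q)\cap\mathbf 1=0.
$$
The slope of $\mathbf 1$ is minimal in $\mathbf D(\M)$. By (b), the smallest overconvergent subobject containing $\mathbf D(\mathcal Q)$ also meets $\mathbf 1$ trivially. By (a), it maps isomorphically onto a direct summand of $\mathbf D(B)$. So some nonzero endomorphism $\alpha$ of $B[p^\infty]$ extends to a map $\M\to B[p^\infty]$.

By (c), $\alpha\in\End(B)\otimes\Z_p$. As $B(L_0)$ is finitely generated, $\alpha y=0$ in $B(L_0)\otimes\Q_p$. This is impossible: evaluation at $y$ is injective on $\End(B)$, and remains so after tensoring with $\Q_p$.
\end{proof}

\section{Ultrapowers}
\label{sect:ultra}

\begin{nota}\label{nota:ultra}
Let $K$ be the separable closure of $\overline\F_p(t)$. Fix a nonprincipal ultrafilter on a countable set $I$, and denote ultrapowers by a star. Put
$$
\Om=\st K,\qquad\U=\st{\overline K},\qquad k=\st{\overline\F_p},
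$$
and define $\C\supset k$ and $L\supset K$ as in Notations~\ref{nota:L}.

Let $A/K$ be a product of simple abelian varieties, pairwise equal or nonisogenous. We assume that each factor is either {\em constant}, that is, defined with all its endomorphisms over a fixed $\F_q$, or {\em nonisotrivial}, that is, not isogenous over $\overline K$ to a variety defined over $\overline\F_p$.

Let $\sigma$ be the $q$-th power map. Each $a\in\st\Z$ defines an automorphism $\sigma^a$ of $\U$. The group $\Ga=\st\Z/\Z$ is a nonzero ordered $\Q$-vector space. The {\em level} $v(z)\in\Ga$ of $z\in\U\setminus k$ is the class of the largest $a$ with $z\in\sigma^a\Om$; on $k$ we put $v=\infty$. The level of a tuple or a point is the least level of its affine coordinates. Thus
$$
\{v\ge0\}=\overline\Om,\qquad\{v>0\}=\C.
$$
For a sequence $y=(y_i)_{i\in I}$ of points on abelian varieties of fixed dimension, $\rk^*(y)$ is the dimension, for almost all $i$, of the smallest algebraic subgroup containing $y_i$.
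\end{nota}

The fields $\overline K$ and $\C$ are linearly disjoint over $\overline\F_p$. By specialization, a nonisotrivial factor of $A$ is not isogenous over $\U$ to a variety defined over $\C$.

\begin{prop}\label{prop:free}
Let $B=\prod_j\sigma^{a_j}(A_j)$, where the $A_j$ are simple factors of $A$ and $0\le a_j\in\st\Z$. Then every free $y\in B(\Om)$ satisfies
$$
\dim B-\rk^*(y)\le\td(y/L).
$$
\end{prop}

\begin{proof}
Note that $B$ is defined over $L$. Represent $(B,y)$ by pairs $(B_i,y_i)$ over $K$, and let $c$ be the left side. There are quotients $B_i\to Q_i$ by abelian subvarieties, with $\dim Q_i=c$, in which $y_i$ becomes torsion. Choose compatible $p$-power division points $\tilde y_i$ of $y_i$.

By Lemma~\ref{lemm:pdiv}(2), for almost all $i$ there are isogenies $\psi_i:Q_i^\circ\to G_0$ over $\overline K$, of bounded degree, to one product $G_0$ of standard groups. The image of $\tilde y_i$ lies in $V_pQ_i$, which is spanned by homomorphic images of $V_pA$. So the image $\eta_i$ of $\kappa(\tilde y_i)$ in $TG_0(R_K)$ belongs to
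$$
S(A,G_0)\cap TG_0(R_K).
$$
This is a $p$-adically separated $\Z_p$-submodule of a finite-dimensional space, hence compact. Let $\eta_0$ be the limit of the $\eta_i$ along the ultrafilter.

For each $n$, take the ultraproduct of the $Q_i^\circ[p^n]$. These form a $p$-divisible quotient $\G$ of $B^\circ$ over $\Om$, of dimension $c$, with an isogeny $\psi:\G\to G_0$ over $\U$. By Lemma~\ref{lemm:pdiv}(1), the quotient is defined over $L$ and $\psi$ over $\overline L$. In the same way, the $\tilde y_i$ define a lift $\tilde y$. Let $\xi$ be the image of $\kappa(\tilde y)$ in $H(F,\G)$, where $F$ is the separable closure of $L(y)$.

For each $n$, the components of $\eta_i$ in $G_0[p^n]$ have coordinates in $\overline K[\epsilon^{1/p^m}]/(\epsilon)$, with $m$ independent of $i$. They agree with the component of $\eta_0$ for almost all $i$. Hence $\psi\xi=\eta_0$ over $\Om$. Thus $\eta:=\psi^{-1}\eta_0\in V\G(R_L)$ is a cocycle, and $\xi-\eta\in H(F,\G)$ vanishes over $\Om$.

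Suppose that $c>\td(y/L)$. By Proposition~\ref{prop:ax}, $f\xi=f\eta$ for some nonzero $f:\G\to G$ over $L$, with $G$ standard. By Lemma~\ref{lemm:fiber}, $f$ induces a nonzero map $f':(B/B_y)^\circ\to G$. The image $y'$ of $y$ in $B/B_y$ is free and $L$-rational. By Lemma~\ref{lemm:inj},
$$
f'\kappa(\tilde y')=f\psi^{-1}\eta_0\in S(A,G)
$$
over $L$. This contradicts Proposition~\ref{prop:indep}.
\end{proof}

\section{Entropy}
\label{sect:entropy}

In this section and the next, fields are algebraically closed subfields of $\U$ containing $k$, and $\langle\cdots\rangle$ denotes the field generated. The field $\langle\sigma^\gamma u\rangle$ is then well defined for $\gamma\in\Ga$. For a finite tuple $u$ and $\Phi\subset\Ga$, write $\sigma^\Phi u=(\sigma^\gamma u)_{\gamma\in\Phi}$, and put
$$
h(u):=\td(u/\sigma^{>0}u).
$$
The following lemma is the analogue of Pinsker's formula in ergodic theory.

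\begin{lemm}\label{lemm:pinsker}
The ratio $\td(\sigma^\Phi u)/|\Phi|$ tends to $h(u)$ along F{\o}lner sets $\Phi\subset\Ga$. For every initial segment $J\subset\Ga$,
$$
h(u',u'')=\td(u''/\sigma^{>0}u'',\sigma^{\Ga\setminus J}u')+\td(u'/\sigma^{>0}u',\sigma^{-J}u'').
$$
\end{lemm}

\begin{proof}
Order the twists of each tuple by decreasing exponent, and let $\sigma^\beta u'$ precede $\sigma^\gamma u''$ exactly when $\beta-\gamma\notin J$. This is an invariant total order. Compute $\td(\sigma^\Phi u',\sigma^\Phi u'')$ by adjoining the twists in this order. Each contributes at least the corresponding term on the right. A transcendence degree is attained over finitely many generators, so there is a finite $\Sigma\subset\Ga$ such that equality holds at $\gamma$ whenever $\gamma+\Sigma\subset\Phi$. The limit is therefore the right side. Taking $u''$ empty gives the first assertion, and the formula follows.
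\end{proof}

In particular, $h(u)\le h(u')$ if $u$ is algebraic over twists of $u'$.

Let $B$ be a constant factor of $A$, with Frobenius endomorphism $\pi$. Put $D=\End(B)\otimes\Q$ and let $\mathsf E$ be its center. The group
$$
M_B:=B(\U)/B(k)
$$
is a vector space over $\st D$. Let $\E\subset\st{\mathsf E}$ be the subfield generated, in the ordinary sense, by $\mathsf E$ and all $\pi^a$, $a\in\st\Z$. Then $\D:=D\otimes_{\mathsf E}\E$ is a division subring of $\st D$.

On $M_B$ the level is ultrametric and $D^\times$-invariant, and $v(\pi^az)=a+v(z)$. Hence $v(\theta z)=v(\theta)+v(z)$ for a valuation $v$ of $\D$, with ring $\mo$, maximal ideal $\mm$ and residue ring $D$. We write $\pi^\gamma$ for $\pi^a$, where $a$ represents $\gamma$.

We treat all constant factors at once, linear notions being understood separately for each $B$. A tuple $w$ of vectors is a point, modulo $k$-points, of a product $\mathbf B(w)$ of constant factors. Put $|w|=\dim\mathbf B(w)$. Call $w$ {\em generic} over a field if it has transcendence degree $|w|$ over it.

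\begin{lemm}\label{lemm:sat}
Let $s$ be a finite tuple and $\N$ a finite-dimensional $\D$-space of vectors. Then $h=h(s,z)$ is the same for all finite spanning tuples $z$ of $\N$. If $z=(z',z'')$ and $J$ is an initial segment, then
\begin{align}
h&=\td(s,z/\sigma^{>0}s,\mm z),\label{eqn:h1}\\
h&=\td(z''/\mm z'',\sigma^{\Ga\setminus J}(s,\mo z'))+\td(s,z'/\sigma^{>0}s,\mm z',\pi^{-J}\mo z'').\label{eqn:h2}
\end{align}
\end{lemm}

\begin{proof}
Let $\theta$ be an $\mathsf E$-linear combination of powers $\pi^a$ with $v(\theta)=0$. Then $z$ and $\theta^{-1}z$ are interalgebraic over $\sigma^{>0}(\theta^{-1}z)$. Lemma~\ref{lemm:pinsker}, with $J=\emptyset$, gives $h(s,\theta^{-1}z)=h(s,z)$. Any finitely many elements of $\D$ have a common denominator of this form, whence the first claim. The fields in \eqref{eqn:h1} and \eqref{eqn:h2} are directed unions, over $\theta$, of the fields of Lemma~\ref{lemm:pinsker} for the tuples $(s,\theta^{-1}z)$. The formulas follow by passing to the limit.
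\end{proof}

\section{Frobenius relations}
\label{sect:frob}

Keep $s$, $\N$ and $h$ as in Lemma~\ref{lemm:sat}, and assume that $v(s)\ge0$. Let $y$ be a maximal tuple in $\N$ all of whose nontrivial $D$-linear combinations have level $0$. It is $\D$-linearly independent. Every vector of level $\ge0$ is a $D$-combination of $y$ plus a vector of positive level.

The tuple $y$ need not span $\N$, since $\N$ may contain pseudo-limits in the sense of Kaplansky. The next proposition says that each missing vector costs its full dimension in entropy.

\begin{prop}\label{prop:defect}
If $(y,w)$ is a basis of $\N$, then
$$
h\ge\td(s,y/\C)+|w|.
$$
\end{prop}

\begin{proof}
A {\em lattice} is a module $\La=\mo y+\mo w$, where $(y,w)$ is a basis of $\N$ and $v(w)>0$. Put $P(\La)=\langle\sigma^{>0}s,\mm\La\rangle\subset\C$, and let $W(\La)$ be the locus of $w$ over $P(\La)$. Up to isogeny and translation it depends only on $\La$. By \eqref{eqn:h1},
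$$
\dim W(\La)=h-\td(s,y/P(\La),w).
$$
So it suffices to find a lattice with $W(\La)=\mathbf B(w)$.

The field $\langle P(\La),w\rangle$ is generated by $\sigma^{>0}s$ and the vectors of positive level in $\La$. Hence $\dim W(\La)$ is nondecreasing in $\La$. Choose $\La$ with $\dim W(\La)$ maximal and, subject to this, with the stabilizer of $W(\La)$ of least dimension. After a $D$-linear change of basis,
$$
w=(w',w''),\qquad W(\La)=\mathbf B(w')\times W'',
$$
where $W''$ has finite stabilizer. Assume that $w''$ is nonempty; we derive a contradiction. Put
$$
\nu=\dim W'',\quad Z=W''-w'',\quad\La'=\mo y+\mo w',\quad\N'=\D\La'.
$$

\step{1} A {\em prolongation of depth $\gamma\ge0$} is a lattice $\La_1\supset\La$ with a basis $(y,w',z)$ such that
\begin{itemize}
\item $z=\pi^{-\gamma}(w''-u)$ for a tuple $u$ in $\N'$, and $v(z)>0$;
\item $w'$ is generic over $P(\La_1)$.
\end{itemize}
By maximality, $\td(w',z/P(\La_1))=|w'|+\nu$. We call the prolongation {\em split} if $\td(z/P(\La_1))=\nu$. Note that the inequality $\td(z/P(\La_1))\le\nu$ implies the second condition above.

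We claim that the locus of $z$ over $\langle P(\La_1),w'\rangle$ is
\begin{equation}\label{eqn:shape}
\sigma^{-\gamma}(Z)+z.
\end{equation}
We may assume that $\gamma>0$. The entries of $u$ lie in $\mm y+\mo w'$. So the locus of $\pi^\gamma z$ over $\langle P(\La),w'\rangle$ is $W''-u$. This field contains $\sigma^\gamma\langle P(\La_1),w'\rangle$, over which the locus also has dimension $\nu$. The two loci coincide, which gives \eqref{eqn:shape}.

Take a maximal chain of split prolongations $\La_\gamma$, indexed by their depths and starting with $\La_0=\La$. Let $(y,w',z_\gamma)$ be their bases. Let $J$ be the initial segment generated by the depths, and put
$$
\La_\infty=\bigcup\La_\gamma,\qquad P_\infty=\bigcup P(\La_\gamma).
$$

\step{2} The chain has no last term. Indeed, the equality $\td(z_\gamma/P(\La_\gamma))=\nu$ involves finitely many generators of $P(\La_\gamma)$. Replacing $z_\gamma$ by $\pi^{-\delta}z_\gamma$, for small $\delta>0$, therefore gives a larger split prolongation.

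For depths $\gamma<\gamma'$ write $z_\gamma=\pi^{\gamma'-\gamma}z_{\gamma'}+u$. Then $u\equiv\alpha(w')$ modulo $\mm\La'$, with $\alpha$ a $D$-linear map. Over $P(\La_\gamma)$, the point $\pi^{\gamma'-\gamma}z_{\gamma'}$ has transcendence degree at most $\nu$. Also, $w'$ is generic over $\langle P(\La_\gamma),z_\gamma\rangle$, and the locus of $z_\gamma$ has finite stabilizer by \eqref{eqn:shape}. This forces $\alpha=0$. Hence $z_\gamma$ lies in $\mm\La_\infty$, and $(y,w')$ is a $D$-basis of $\La_\infty/\mm\La_\infty$.

Every nontrivial $D$-combination of $(y,w')$ is transcendental over $P_\infty$, because $P_\infty\subset\C$ and $w'$ is generic over $P_\infty$. Finally, \eqref{eqn:h1} gives
\begin{equation}\label{eqn:hnu}
\td(s,y,w'/P_\infty)=h-\nu.
\end{equation}

\step{3} We claim that for each entry $\omega$ of $w''$ there is a $u\in\N'$ such that $\omega-u\in\pi^\gamma\La_\infty$ for all $\gamma\in J$.

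Suppose not. Say that a vector has {\em order} $\beta$ if it lies in $\pi^\beta\La_\infty\setminus\pi^\beta\mm\La_\infty$. Nonzero vectors of $\N'$ have an order, and $\omega\in\N'+\pi^\gamma\La_\infty$ for each $\gamma\in J$. It follows that every nonzero vector of $\N'+\D\omega$ has an order.

Let $n$ be the dimension of $\N'$ in the space $M_B$ containing $\omega$, and let $\Phi\subset\Ga$ be finite. In $M_B$, the vectors $\pi^\Phi(y,w',\omega)$ span a $D$-space of dimension $(n+1)|\Phi|$. Each order accounts for at most $n$ dimensions. So $n\geq1$, and at least $|\Phi|/n$ orders outside $\Phi$ occur in this space.

Let $c$ be a finite tuple generating the field of definition of $Z$. It is interalgebraic with $w''$ over $P(\La)$, since $W''$ has finite stabilizer. Consequently,
$$
\td(c/P(\La))=\nu,\qquad\sigma^{>0}c\subset P(\La),\qquad h(s,y,w,c)=h.
$$
By \eqref{eqn:shape} and splitness, $\sigma^{-J}c\subset P_\infty$. Consider the following items:
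\begin{itemize}
\item[(i)] $\sigma^\beta(s,y,w')$, for $\beta\in\Phi$;
\item[(ii)] a vector of order $\beta$ in the above $D$-space, for each $\beta\notin\Phi$ which occurs;
\item[(iii)] $\sigma^\gamma c$, for $\gamma\in\Phi$.
\end{itemize}
Order (i) and (ii) by decreasing $\beta$, and (iii) by decreasing $\gamma$. Let $\beta$ precede $\gamma$ exactly when $\beta-\gamma\notin J$.

The predecessors of an item (i) or (ii) lie in $\sigma^\beta P_\infty$. Those of an item (iii) lie in $\sigma^\gamma P(\La)$, because $\pi^\delta\La_\infty\subset\mm\La$ for $\delta\notin J$. The three kinds of items thus contribute at least $h-\nu$, $1$ and $\nu$ to the transcendence degree. Hence
$$
\td(\sigma^\Phi(s,y,w,c))\ge(h+1/n)|\Phi|,
$$
contradicting Lemma~\ref{lemm:pinsker}.

\step{4} By Step 3, there is a tuple $z=w''-u$ such that $z_\gamma\equiv\pi^{-\gamma}z$ modulo $\mm\La'$ for all depths $\gamma$. In particular, $v(z)\in\Ga\setminus J$.

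Suppose first that $\Ga\setminus J$ has no least element. By \eqref{eqn:h2} and \eqref{eqn:hnu},
$$
\td(z/\mm z,\sigma^{\Ga\setminus J}(s,\La'))=\nu.
$$
Only finitely many exponents are needed here. Choose $\gamma\notin J$ smaller than all of them and than $v(z)$. Then $\pi^{-\gamma}z$ defines a split prolongation containing $\La_\infty$, contrary to the maximality of the chain.

Suppose now that $\gamma=\min(\Ga\setminus J)$ exists. Subtract a $D$-combination of $y$ from $\pi^{-\gamma}z$ to get a tuple $z_1$ of positive level. The lattice $\La_1=\La'+\mo z_1$ has $P(\La_1)=P_\infty$, so it is a prolongation. By \eqref{eqn:shape}, the stabilizer of $W(\La_1)$ meets $0\times\mathbf B(w'')$ in a finite group. By the choice of $\La$, its dimension is at least $|w'|$. Its identity component is therefore, up to isogeny, the graph of a $D$-linear map $\alpha$. With the basis $(y,w',z_1-\alpha(w'))$, the prolongation $\La_1$ is split. This again contradicts maximality.
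\end{proof}

For a nonisotrivial factor $B$, put $M_B=B(\U)\otimes\Q$ and $\D=D=\End(B)\otimes\Q$, with center $\E=\mathsf E$. For $x\in A^m(\U)$, let $\N_B(x)\subset M_B$ be the $\D$-span of the $B$-coordinates of $x$, and put
$$
\rk(x)=\sum_B\dim B\cdot\dim_\D\N_B(x).
$$

\begin{coro}\label{coro:rank}
Every $x\in A^m(\U)$ satisfies
$$
\rk(x)-\rk^*(x)\le\td(x/\overline K).
$$
\end{coro}

\begin{proof}
For nonisotrivial $B$, filter $\N_B(x)$ by the $D$-subspaces $\{v\ge-\gamma\}$, $\gamma\ge0$. Choose adapted bases, and group their elements into tuples $x_0,\dots,x_l$ according to the values $0=a_0<\cdots<a_l$ of $\max(0,-v)$. Put $y_j=\sigma^{a_j}x_j$.

Apply Proposition~\ref{prop:defect} with $s=(t,y_0,\dots,y_l)$ and with $\N$ spanned by the coordinates of $x$ in the constant factors. Let $(y',w)$ be the resulting basis, and $y=(y_0,\dots,y_l,y')$. After multiplication by a power of $p$, this is an $\Om$-point of a variety $\mathbf B$ as in Proposition~\ref{prop:free}. We have
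$$
\dim\mathbf B=\rk(x)-|w|,\qquad\rk^*(y)\le\rk^*(x).
$$
Since $h\le h(t,x)\le\td(x/\overline K)+1$, we also have
$$
\td(y/L)\le\td(x/\overline K)-|w|.
$$

It remains to check that $y$ is free. There are no nonzero homomorphisms between the varieties carrying $y_0,\dots,y_l,y'$. Otherwise, after a twist, a nonisotrivial factor would be isogenous to a variety over $\C$. The variety carrying $y_0$ has trace zero, and the entries of $y_0$ are linearly independent. The other varieties are defined over $\C$, and every nontrivial $D$-combination of the entries of $y_j$ ($j\ge1$) or of $y'$ has level $0$. So $y$ is free, and Proposition~\ref{prop:free} applies.
\end{proof}

\section{Proof}
\label{sect:proof}

We now deduce Theorems~\ref{thm:main} and~\ref{thm:curves}.

\step{1} It suffices to treat $\K=\overline K$. In general, choose $\overline K\subset\K$. Spread out $A$, its endomorphisms and $X$ over a finitely generated $\overline K$-algebra, with $A$ an abelian scheme and $X$ flat. Extend a closed point to a place of $\K$ with residue field $\overline K$. Reduction is surjective on points of $A$ and preserves $X$-dependence. Independent tuples exist on the reduction, since nonzero abelian varieties over $\overline K$ have infinite rank \cite[Theorem 10.1]{FJ}. Any lift of such a tuple will do.

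The assertion is invariant under isogeny. After replacing $t$ by a $p$-power root, we may assume that $A$ is as in Notations~\ref{nota:ultra}. Fix an independent tuple $e$.

\step{2} Let $B$ be a constant factor, and let $\ell_1,\dots,\ell_m$ be linear forms on $\Z^N$ with coefficients in the integers of $\mathsf E$. Consider those $b\in\Z^N$ at which some nonzero form $\sum\pi^{a_j}\ell_j$, with $a_j\in\Z$, vanishes. We claim that they have density zero.

Let $b\in[-T,T]^N$. Split the sum into minimal subsums vanishing at $b$. One of them is a nonzero form; assume that it is the whole sum, with $a_1\le\cdots\le a_m$. For $l<m$, the algebraic integer
$$
\sum_{j>l}\pi^{a_j-a_{l+1}}\ell_j(b)=-\sum_{j\le l}\pi^{a_j-a_{l+1}}\ell_j(b)
$$
is nonzero, and all its conjugates are $O(Tq^{(a_l-a_{l+1})/2})$. Hence $a_{l+1}-a_l=O(\log T)$. So $b$ lies on one of $O((\log T)^m)$ hyperplanes, which proves the claim.

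\step{3} Suppose that the set $I$ of those $b$ for which $\sum b_je_j$ is $X$-dependent does not have density zero. Take an ultrafilter on $I$ containing no set of density zero. We obtain $b\in(\st\Z)^N$, $x\in X(\U)$ and a relation
\begin{equation}\label{eqn:rel}
n\sum b_je_j=\sum\varphi_i(x_i),\qquad0\ne n\in\st\Z,\quad\varphi_i\in\st{\End(A)}.
\end{equation}
For every simple factor $B$, the entries of $b$ are linearly independent over $\E$. This follows from Step 2 if $B$ is constant, and from the fact that hyperplanes have density zero otherwise.

\step{4} Let $B$ have multiplicity $m$ in $A$. Let $\mathcal R$ be the space of $\D$-linear relations among the $B$-coordinates of $(x,e)$. As $e$ is independent, $\dim_\D\mathcal R\le rm$. The $B$-coordinates of \eqref{eqn:rel} give $m$ relations over $\st D$. We claim that they are linearly independent modulo $\st D\cdot\mathcal R$.

Otherwise, compare the coefficients of $e_1,\dots,e_N$ in a suitable copy of $B$. We find that $b$ lies in the $\st D$-span of at most $rm$ vectors of $\D^N$. Expanding in an $\mathsf E$-basis of $D$, we see that it lies in the $\st{\mathsf E}$-span of at most
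$$
rm[D:\mathsf E]\le4rg^2<N
$$
vectors of $\E^N$. Some nonzero linear form over $\E$ then vanishes at $b$, contrary to Step 3.

Summing over $B$, we get
$$
\rk(x,e)-\rk^*(x,e)\ge g>\dim X\ge\td(x,e/\overline K).
$$
This contradicts Corollary~\ref{coro:rank}. So $I$ has density zero.

\step{5} Let $Y$ be the Zariski closure of the set of points which are not $X$-dependent. The group $\Sigma$ generated by the $e_j$ is Zariski dense in $A$. By Step 4, any finitely many $\Sigma$-translates of $Y$ have a common point. By noetherianity, so do all of them. Thus $Y$ contains a coset of $\Sigma$, and $Y=A$. Theorem~\ref{thm:main} is proved.

\step{6} In Theorem~\ref{thm:curves} we may assume that $g\ge2$. Embed $C$ in its Jacobian $A$ by means of a point $c_0$, and take $X=C^{g-1}\subset A^{g-1}$. If a nonzero section of $\mathcal L^m$ has divisor $\sum_{i=1}^{g-1}m_ix_i$, then
$$
m\,[\mathcal L(-dc_0)]=\sum m_i\,[x_i-c_0],
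$$
so that $\mathcal L(-dc_0)$ is $X$-dependent. Theorem~\ref{thm:curves} now follows from Theorem~\ref{thm:main}. \qed

\end{document}
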